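# Liouville Brownian motion at the endpoint γ = 2: traps and purely singular continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garban, Rhodes and Vargas proved that for γ < 2 Liouville Brownian motion can be started from every point and is a Feller diffusion. We determine what becomes of this theorem, and of the generator, at γ = 2. The process is still a diffusion from every point, but its law is continuous in the starting point exactly on a dense polar set of traps. In every open set the generator has spectrum [0,∞) and no eigenvalues. In every bounded open set its spectrum is purely singular continuous. It was previously known that 0 lies in the essential spectrum.

## 1. Known results and new results

Let $h$ be the massive Gaussian free field on $\mathbb R^2$, with covariance $\log(1/|x-y|)+O(1)$ near the diagonal. Liouville Brownian motion (LBM) is planar Brownian motion $(W,\mathbf P_x)$ time-changed by the Liouville measure $e^{\gamma h}dx$.

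The main theorem of [GRV] says that for γ < 2, almost surely, LBM is a conservative symmetric diffusion from every starting point, and its law depends continuously on that point. In particular it is Feller. A construction from one fixed point was given independently in [B]. For γ < 2 the heat kernel is now known to be continuous, and the spectrum in a bounded domain is discrete [MRVZ, AK], obeys a Weyl law [BW] and is simple [C].

At γ = 2 the Liouville measure is
$$\mu=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\;\varepsilon^2e^{2h_\varepsilon}dx,$$
where $h_\varepsilon$ is a mollification [DRSV1, DRSV2, JS, L]. The best results I know in this case are the following.

* **Rhodes and Vargas [RV]** construct critical LBM as a diffusion on a set of starting points of full $\mu$-measure. Almost surely $\mu$ charges no polar set. For Lebesgue-a.e. starting point, the additive functional $F^0$ with Revuz measure $\mu$ is a.s. an increasing homeomorphism of $[0,\infty)$. They note that the continuity of the logarithmic potential, on which [GRV] rests, is unlikely to hold.
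* **Wong [W, Theorem 1.7]** proves, for the zero-boundary field, that 0 belongs to the essential spectrum of the generator.

Write $\vartheta$ for the time shift. For an arbitrary starting point put $F_0=0$ and
$$F_t=\lim_{\varepsilon\downarrow0}F^0_{t-\varepsilon}\circ\vartheta_\varepsilon\in[0,\infty],\qquad \mathcal B_t=W_{\inf\{s:F_s>t\}}. \tag{1}$$
Any additive extension of $F^0$ that is continuous at time 0 must be given by (1). Call $x$ a *trap* if $\mathcal B$ is $\mathbf P_x$-a.s. constant.

**Theorem 1 (every starting point).** At γ = 2, almost surely:

1. $\mathcal B$ is a conservative, $\mu$-symmetric strong Markov process on all of $\mathbb R^2$ with continuous paths. From any point that is not a trap, $F$ is a.s. a homeomorphism of $[0,\infty)$.
2. The traps form a polar dense $G_\delta$ set. The law of $\mathcal B$ is continuous at a starting point $x$ if and only if $x$ is a trap.
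3. For every $t>0$ and every nonzero $f\in C_c(\mathbb R^2)$, the function $P_tf(x)=\mathbf E_xf(\mathcal B_t)$ has no continuous $\mu$-version. Thus the range γ < 2 in the Feller theorem of [GRV] is optimal.

For a nonempty open set $D\subseteq\mathbb R^2$, let $H_D\ge0$ be the self-adjoint operator on $L^2(D,\mu)$ whose form is the closure of $\mathcal E(u,u)=\frac12\int|\nabla u|^2dx$ on $C_c^\infty(D)$. Then $-H_D$ generates critical LBM killed on leaving $D$, and the form domain lies in $H^1_{\rm loc}(\mathbb R^2)\cap L^2(\mu)$; see [RV] and [FOT, §6.2]. Our main result is the following.

**Theorem 2 (the spectrum).**

1. Almost surely, $\sigma(H_D)=[0,\infty)$ for every $D$.
2. For each $D$, almost surely $H_D$ has no eigenvalues.
3. Almost surely, $H_D$ has no absolutely continuous spectrum for any bounded $D$.

Hence, for each bounded $D$, the spectrum is almost surely $[0,\infty)$ and purely singular continuous.

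Section 7 proves the corresponding result for the zero-boundary field of [W]. I do not prove part 3 for unbounded $D$. Parts 1 and 2 come from a local statement.

**Theorem 3 (no local solutions).** Fix $E>0$. Almost surely, for every open set $O$, the only $u\in H^1_{\rm loc}(O)\cap L^2_{\rm loc}(O,\mu)$ satisfying $-\frac12\Delta u=Eu\mu$ in $O$ is $u=0$.

As a guide to the proofs, $\mu$ has about $\sqrt n$ isolated lumps of mass $1/n$ and diameter $e^{-\Theta(n)}$. Each acts as an oscillator with frequency of order one, coupled to its surroundings with strength $n^{-1/2}$. This is just enough for a given energy to resonate at infinitely many scales. The lumps can nevertheless be cut off at a small cost in trace norm.

Excluding eigenvalues by resonances and spectral averaging is an idea from random Schrödinger operators [SW, AW]. Excluding absolutely continuous spectrum by trace-class decoupling goes back to Kato and Rosenblum; see [RS, V, SS]. The rooted measure comes from [DRSV1].

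**Conventions.** Balls $B(x,r)$ are closed, and Sobolev functions are taken quasi-continuous. Events asserting that a function with given properties exists are projections of Borel sets, so they are measurable for the completed measures that we use.

## 2. Preliminaries

### 2.1 A field with finite-range increments

Let $\kappa=\chi*\chi$, where $\chi\ge0$ is smooth, radial, radially nonincreasing and supported in $B(0,1/2)$, normalised so that $\kappa(0)=1$. Let $X_t(x)$ be the continuous centred Gaussian field with
$$\mathbb E[X_s(x)X_t(y)]=\int_0^{s\wedge t}\kappa(e^r(x-y))\,dr,$$
and let $(\mathcal F_t)$ be its filtration. The increments after time $t$ are independent of $\mathcal F_t$ and form a copy of the field scaled in space by $e^{-t}$. They are independent on sets at distance at least $e^{-t}$.

On every bounded set the laws of $h$ and $X_\infty$ are equivalent. Indeed, their spectral densities are $2\pi/(\mathrm m^2+|\xi|^2)$, where $\mathrm m$ is the mass, and $|\xi|^{-2}\int_0^{|\xi|}r\hat\kappa(r)dr$. Both are comparable to $(1+|\xi|)^{-2}$, and their difference is $O((1+|\xi|)^{-4})$. Multiplication by a smooth cutoff is Hilbert–Schmidt from $H^3(\mathbb R^2)$ to $H^1(\mathbb R^2)$, so the Feldman–Hájek theorem applies.

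Theorem 3, Theorem 2(3) and (3) below are local almost sure statements, unaffected by multiplying $\mu$ by a deterministic constant. We may therefore prove them for $X_\infty$. **In Sections 2, 3 and 5, $\mu$ denotes the critical measure of $X_\infty$.** We use three known facts [DRSV1, DRSV2, L].

**(F1)** Almost surely $e^{2X_t-2t}dx\to0$ and $(2t-X_t)e^{2X_t-2t}dx\to\mu$ vaguely. The limit is atomless, has full support, and agrees up to a deterministic constant with the limit by mollification. Also $X_t(x)-2t$ is bounded above, uniformly in $t$ and locally in $x$.

**(F2)** For $\beta>0$ put $S_t(x)=\beta+2t-X_t(x)$. On bounded sets,
$$\mu_t^\beta(dx)=S_t(x)\,1_{\{\min_{s\le t}S_s(x)>0\}}\,e^{2X_t(x)-2t}dx$$
is a uniformly integrable martingale. Its limit satisfies $\mu^\beta\le\mu$ and $\mathbb E\mu^\beta(dx)=\beta\,dx$. On any bounded set, $\mu^\beta=\mu$ for all sufficiently large $\beta$.

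**(F3)** $\mathbb E[\mu(O)^q]<\infty$ for all real $q<1$ and all nonempty bounded open sets $O$.

By (F1), adding a fixed continuous function $g$ to $X_t$ for all large $t$ multiplies $\mu$ by $e^{2g}$. Constants below may depend on $\beta$.

### 2.2 The rooted measure

Let $\widetilde{\mathbb P}_x$ have density $e^{2X_t(x)-2t}$ on $\mathcal F_t$. Under it, $X_t(y)$ has unchanged covariance and mean $2\int_0^t\kappa(e^r(y-x))dr$, and $S=S(x)$ is a Brownian motion from $\beta$.

Let $\mathbb Q_x$ have density $\beta^{-1}S_t1_{\{\min_{[0,t]}S>0\}}$ with respect to $\widetilde{\mathbb P}_x$ on $\mathcal F_t$. Under $\mathbb Q_x$, $S$ is a three-dimensional Bessel process. By (F2), for nonnegative functionals $\Phi$ of the point and the field,
$$\mathbb E\Big[\int\Phi(x)\mu^\beta(dx)\,\Big|\,\mathcal F_n\Big]=\int\mathbb Q_x[\Phi(x)\mid\mathcal F_n]\,\mu_n^\beta(dx). \tag{2}$$
In particular, a translation-covariant property that holds a.s. at $\mu$-a.e. $x$ holds $\mathbb Q_x$-a.s.

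The density of $\mathbb Q_x$ involves only the path at $x$. This gives the following.

**(I)** Let $x\in A$ and $\operatorname{dist}(A,A')\ge e^{-j}$. Under $\mathbb Q_x$, the increments after time $j$ on $A'$ have their original law. They are independent of the pair formed by $\mathcal F_j$ and the increments on $A$.

For integers $j\ge0$ put
$$\mathbb A_j=\mathbb A_j(x)=\{y:e^{-j}<|y-x|\le e^{1-j}\},\qquad \zeta_j=e^{2S_j}\mu(\mathbb A_j).$$

**Lemma 4.** For every real $q<1$, $\ \mathbb Q_x[\zeta_j^q]\le C_q\sqrt{1+j}$.

*Proof.* Let $\omega_j=\sup_{|y-x|\le e^{1-j}}|X_j(y)-X_j(x)|$. We have $\operatorname{Var}(X_j(y)-X_j(y'))\le Ce^{2j}|y-y'|^2$, and on this ball the $\widetilde{\mathbb P}_x$-mean of $X_j(y)-X_j(x)$ is bounded. By the Dudley and Borell inequalities, $\omega_j$ has Gaussian tails under $\widetilde{\mathbb P}_x$, uniformly in $j$. Cauchy–Schwarz gives $\mathbb Q_x[e^{a\omega_j}]\le C_a\sqrt{1+j}$.

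By (F1), scaling and (I), $\zeta_j$ lies between $e^{2\beta-2\omega_j}Z$ and $e^{2\beta+2\omega_j}Z$, where $Z$ is independent of $\mathcal F_j$ and has the $\mathbb P$-law of $\mu(\mathbb A_0)$. Now apply (F3). ∎

For $r\le1/e$ put $\Lambda_r(x)=\int_{B(x,r)}\log^2|x-y|\,\mu(dy)$, and write $\Lambda=\Lambda_{1/e}$. Under $\mathbb Q_x$ we eventually have $\zeta_j\le j^4$, by Lemma 4, and $S_j\ge j^{1/3}$, by the Dvoretzky–Erdős test. Hence
$$\Lambda(x)<\infty\quad\mathbb Q_x\text{-a.s., and }\mathbb P\text{-a.s. for }\mu\text{-a.e. }x. \tag{3}$$
Estimates of this kind appear in [RV].

### 2.3 The Green operator

Let $G=G_D$ be the Dirichlet Green function of $-\frac12\Delta$ in a bounded open set $D$. Call a finite measure $\nu$ on $D$ *admissible* if $\int\log^2|x-y|\,\nu(dy)<\infty$ for $\nu$-a.e. $x$. Put
$$Gf=\int G(\cdot,y)f(y)\nu(dy),\qquad \mathcal C=\{f\in L^2(\nu):G|f|\in L^2(\nu)\}.$$
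An admissible measure is a countable sum of measures of finite energy, so it charges no polar set. Let $R$ be the 1-resolvent of Brownian motion killed outside $D$ and time-changed by $\nu$. It is a symmetric positivity-preserving contraction of $L^2(\nu)$ [FOT, §6.2]. For $\nu=\mu|_D$ it equals $(1+H_D)^{-1}$.

**Lemma 5.** The space $\mathcal C$ is dense and invariant under $R$. The operator $G$ is essentially self-adjoint on $\mathcal C$. Its closure $T\ge0$ satisfies $(1+T)^{-1}=1-R$.

*Proof.* For each $K$, $\mathcal C$ contains every $L^2$ function carried by $\{x:\int G(x,y)^2\nu(dy)\le K\}$. So it is dense. For $f\ge0$ the resolvent equation reads $Gf=Rf+GRf$. Thus $R\mathcal C\subset\mathcal C$ and $(1+G)(1-R)=1$ on $\mathcal C$. The operator $G|_{\mathcal C}$ is symmetric and nonnegative, and $1+G$ has dense range. The claims follow. ∎

## 3. Proof of Theorem 3

### 3.1 Approximate eigenvectors

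**Lemma 6.** Let $T$ be self-adjoint. Let $v$ be a unit vector whose spectral measure gives mass at least $1/4$ to $[a,b]$, and let $1\le\ell\le a/2$. There is a set $J\subset[a/2,2b]$ with $|J|\ge\ell/6$ such that each $s\in J$ admits $\psi\in\operatorname{Dom}T$ with
$$\langle\psi,v\rangle=1,\qquad\|\psi\|\le32b\ell,\qquad\|(T-s)\psi\|\le\ell .$$

*Proof.* Let $\sigma$ be the spectral measure restricted to $[a,b]$. Choose a power of two $\ell_0\in[1/(32b),1/(16b)]$. Call a dyadic interval $I$ *full* if $|I|\ge\ell_0$ and $\sigma(I)\ge|I|^2/\ell^2$. Full intervals have length at most $\ell$, so they lie in $[a/2,2b]$.

The non-full intervals of length $\ell_0$ carry total mass at most $2b\ell_0\le1/8$. So the maximal full intervals $I_i$ carry mass at least $1/8$. Their parents are not full, and hence
$$\tfrac18\le\sum_i4|I_i|^2/\ell^2\le4\Big(\sum_i|I_i|\Big)^2\big/\ell^2 .$$
Take $J=\bigcup I_i$. For $s\in I_i$ take $\psi=1_{I_i\cap[a,b]}(T)v/\sigma(I_i)$. Then $\|\psi\|=\sigma(I_i)^{-1/2}\le\ell/|I_i|$, which gives both bounds. ∎

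### 3.2 Resonant points

Fix $\lambda=1/E$, an open disc $U$ and a smaller concentric open disc $U'$. Let $G=G_U$, and write $G\psi$ for the potential of $\psi\mu$.

Call $x\in U'$ **$(n,L)$-resonant** if there is $\psi\in L^2(\mu)$, supported in $B(x,e^{1-3n})$, such that $G|\psi|\in L^2(B(x,e^{-n}),\mu)$ and
$$\int\psi\,d\mu=1,\qquad\int|\psi|\,d\mu\le e^n,\qquad\|G\psi-\lambda\psi\|_{L^2(B(x,e^{-n}),\mu)}\le L. \tag{4}$$
For $\delta\in(0,1/4)$ put $\rho=\delta\sqrt n$ and
$$\Phi(x)=\frac{1\{x\text{ is }(n,L)\text{-resonant},\ \mu(B(x,e^{-n}))\ge e^{-2\rho}\}}{\mu(B(x,e^{-n}))}.$$
This depends only on the restriction of $\mu$ to $B(x,e^{-n})$.

**Proposition 7.** There are constants $c_\delta>0$ and $\mathcal F_n$-measurable events $\mathcal H_n(x)\subset\{S_n\ge4\rho\}$ with the following properties.

* $\mathbb Q_x(\mathcal H_n(x))$ does not depend on $x$, and $\lim_{\delta\to0}\liminf_n\mathbb Q_x(\mathcal H_n(x))=1$.
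* For each $L\ge1$, all large $n$ and all $x\in U'$, we have $\mathbb Q_x[\Phi(x)\mid\mathcal F_n]\ge c_\delta L$ on $\mathcal H_n(x)$.

*Proof.* **Step 1: reference configurations.** Put $I=\inf_{t\ge n}S_t$ and
$$\mathcal G=\Big\{\min_{[n,4n]}S\ge3\rho,\quad S_{2n}\le\sqrt n/\delta,\quad\min_{[4n,5n]}S\le\rho<\inf_{[5n,\infty)}S\Big\}.$$
By Brownian scaling there is $g_\delta>0$ such that $\mathbb Q_x(\mathcal G\mid\mathcal F_n)\ge2g_\delta$ whenever $4\rho\le S_n\le\sqrt n/\delta$.

Let $\mathcal R$ be the event that all of the following hold:

* $n^{-1/4}\le\zeta_j\le n^4$ for all $j\le5n$;
* $|S_t-S_s|\le\frac18\log n$ for all $s,t\le5n$ with $|t-s|\le1$;
* $\mu(B(x,e^{-n}))\le1$, and $\mu(B(x,r)\cap\{\Lambda>n\})\le\frac14\mu(B(x,r))$ for all $r\le e^{-n}$.

Then $\mathbb Q_x(\mathcal R)\to1$. For the first condition use Lemma 4 with $q=1/2$ and $q=-8$. For the second use Gaussian tails. For the third use (3) and the Besicovitch density theorem for the sets $\{\Lambda\le K\}$. Define
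$$\mathcal H_n(x)=\{4\rho\le S_n\le\sqrt n/\delta,\ \ \mathbb Q_x(\mathcal R^c\mid\mathcal F_n)\le g_\delta\}.$$
This has the first required property, and on it $\mathbb Q_x(\mathcal G\cap\mathcal R\mid\mathcal F_n)\ge g_\delta$.

**Step 2: a shift.** For $|w|\le\rho$, let $\theta_w$ add
$$\frac wn\int_{n\wedge t}^{2n\wedge t}\kappa(e^r(y-x))\,dr$$
to $X_t(y)$. It lowers $S_t$ by $w$ for $t\ge2n$. It replaces $\mu$ by $\mu_w=e^{2w\eta}\mu$, where $0\le\eta\le1$, and $\eta=1-O(e^{-2n})$ on $B(x,e^{1-3n})$.

On $\mathcal H_n(x)$, every functional $\Xi\ge0$ satisfies
$$\mathbb Q_x[\Xi\mid\mathcal F_n]\ge e^{-2}\,\mathbb Q_x[\Xi\circ\theta_w;\ \mathcal G,\ w<I\mid\mathcal F_n]. \tag{5}$$
To see this, first let $\Xi$ be $\mathcal F_{t_0}$-measurable, and take $t\ge\max(t_0,2n)$. If $w<I$, the shifted path stays positive. The Cameron–Martin formula under $\widetilde{\mathbb P}_x$ therefore bounds the left side below by
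$$\mathbb Q_x\Big[\Xi\circ\theta_w\;e^{w(S_{2n}-S_n)/n-w^2/(2n)}\,\frac{S_t-w}{S_t};\ w<I\ \Big|\ \mathcal F_n\Big].$$
On $\mathcal G$ the exponential is at least $e^{-2}$. Let $t\to\infty$, using $S_t\to\infty$ and Fatou's lemma. The resulting inequality between finite measures extends from the algebra $\bigcup_t\mathcal F_t$ to the σ-field it generates. This proves (5).

**Step 3: the spectral measure of a small ball.** Fix a configuration in $\mathcal G\cap\mathcal R$, with $n$ large. The shell $\Sigma=\{e^{-3n}<|y-x|\le e^{-n}\}$ has mass at most $2n^5e^{-6\rho}$. Averaging over $r\in[e^{-3n},e^{1-3n}]$, we can choose such an $r$ with
$$\int_\Sigma\log^2\big||y-x|-r\big|\,\mu(dy)\le Cn^7e^{-6\rho}. \tag{6}$$
Put $B=B(x,r)$, $m_0=\mu(B)$ and $\nu=\mu|_B/m_0$. Some integer $j\in[4n,5n]$ has $S_j\le I+\frac18\log n$, and $\mathbb A_j\subset B$. Hence
$$n^{-1/2}e^{-2I}\le m_0\le1,\qquad I\le\rho. \tag{7}$$
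Let $T$ be the operator of Lemma 5 for $\nu$ and $U$. Let $\sigma$ be the spectral measure of the unit vector $1\in L^2(\nu)$. We claim that
$$\sigma([a,b])\ge\tfrac14\qquad\text{for }a=n/16,\quad b=ne^\rho. \tag{8}$$

Let $\phi$ be the logarithmic cutoff equal to 1 on $B(x,e^{1-3n})$ and to 0 outside $B(x,e^{-n})$. Then $\mathcal E(\phi,\phi)=\pi/(2n-1)\le2/n$. Cauchy–Schwarz for $\mathcal E$ gives
$$\Big(\int f\,d\nu\Big)^2\le\frac2n\langle f,Tf\rangle$$
for $f\in\mathcal C$, and hence for $f\in\operatorname{Dom}T$. Taking $f=1_{[0,a]}(T)1$ gives $\sigma([0,a])\le2a/n=1/8$.

Next let $A=B\cap\{\Lambda\le n\}$. In $L^2(\nu)$ we have $\|1-1_A\|\le1/2$. By Minkowski's inequality and (7),
$$\|T1_A\|\le C\sqrt{n/m_0}\le Cn^{3/4}e^\rho .$$
Thus $\sigma((b,\infty))^{1/2}\le\frac12+\|T1_A\|/b=\frac12+o(1)$. This proves (8).

Apply Lemma 6 with $\ell=L\sqrt n/(17\sqrt\lambda)$, and recall that $\mathcal C$ is a core. We obtain $J\subset[n/32,2b]$ with $|J|\ge\ell/6$ and, for each $s\in J$, a function $\psi_0\in\mathcal C$ with
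$$\int\psi_0\,d\nu=1,\qquad\|\psi_0\|_{L^2(\nu)}\le n^2e^\rho,\qquad\|(T-s)\psi_0\|_{L^2(\nu)}\le2\ell .$$

**Step 4: tuning the mass.** For $s\in J$ put $m=\lambda/s$ and $w=\frac12\log(m/m_0)$. Then
$$\lambda e^{-\rho}/(2n)\le m\le32\lambda/n,$$
so (7) gives $-\rho\le w<I$. On $B$ we have $\mu_w=mq\,\nu$ for a function $q=1+O(e^{-n})$. Everywhere $\mu_w\le e^{2\rho}\mu$.

Set $\psi=\psi_0/(mq)$ on $B$ and $\psi=0$ elsewhere, so that $\psi\mu_w=\psi_0\nu$. We check (4) for $\mu_w$. The first two conditions are immediate. On $B$,
$$G(\psi\mu_w)-\lambda\psi=(T-s)\psi_0+s(1-1/q)\psi_0 .$$
Its $L^2(B,\mu_w)$ norm is at most $\sqrt{2m}\,(2\ell+o(1))\le16L/17+o(1)$.

For $y\in\Sigma\setminus B$ we have $G(|\psi|\mu_w)(y)\le Cn^2e^\rho\,|\log(|y-x|-r)|$. By (6), the squared $L^2(\Sigma\setminus B,\mu_w)$ norm of this function is at most $Cn^{11}e^{-2\rho}=o(1)$. Together with $\psi_0\in\mathcal C$, this also gives the required integrability. So $x$ is $(n,L)$-resonant for $\mu_w$.

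Moreover $\mu_w(\Sigma)\le2n^5e^{-4\rho}=o(m)$, so $e^{-2\rho}\le\mu_w(B(x,e^{-n}))\le2m$. Therefore $\Phi\circ\theta_w\ge s/(2\lambda)$. Since $|dw|=ds/(2s)$,
$$\int_{-\rho}^{I}\Phi\circ\theta_w\,dw\ge\frac{|J|}{4\lambda}\ge\frac{\ell}{24\lambda}\qquad\text{on }\mathcal G\cap\mathcal R .$$
Integrating (5) over $w\in[-\rho,\rho]$ gives
$$2\rho\,\mathbb Q_x[\Phi\mid\mathcal F_n]\ge e^{-2}g_\delta\,\ell/(24\lambda).$$
As $\ell/\rho=L/(17\delta\sqrt\lambda)$, the proposition follows. ∎

### 3.3 Resonant points accumulate at most points

Fix $\varepsilon>0$ and $r\le1/e$. Let $Z_{n,L}$ be the set of $(n,L)$-resonant points $x\in U'$ such that
$$\mu(\mathbb A_n(x))\le n^{-2},\qquad\int_{e^{1-n}<|y-x|\le r}\log^2|x-y|\,\mu(dy)\le\varepsilon^2. \tag{9}$$
Consider all limits of sequences $x_i\in Z_{n_i,L}$, where $n_i\to\infty$ and $L\in\mathbb N$ is fixed along the sequence. Let $Z=Z(\varepsilon,r)$ be the closure of this set of limits.

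**Lemma 8.** $\mathbb E\,\mu^\beta(U'\setminus Z)\le p(r):=\beta|U'|\,\mathbb Q_0(\Lambda_r(0)>\varepsilon^2)$.

By (3), $p(r)\to0$ as $r\to0$.

*Proof.* For fixed $\delta,L$ and large $n$, define on $U'$
$$\Psi(x)=\frac{1_{\mathcal H_n(x)}\Phi(x)}{\mathbb Q_x[\Phi(x)\mid\mathcal F_n]},\qquad\pi_n(dx)=\Psi(x)\mu^\beta(dx).$$
The measure $\pi_n$ is carried by resonant points.

Partition the plane into squares of side $e^{-n}/2$. Each square $Q$ lies in $B(x,e^{-n})$ for every $x\in Q$. Hence Proposition 7 gives $\pi_n(Q)\le1/(c_\delta L)$. Given $\mathcal F_n$, the restriction $\pi_n|_Q$ is independent of $\pi_n|_{Q'}$ for all but a bounded number of squares $Q'$.

Let $\phi\in C_c(U')$ with $0\le\phi\le1$. By (2),
$$\mathbb E[\pi_n(\phi)\mid\mathcal F_n]=\int\phi\,1_{\mathcal H_n}\,d\mu^\beta_n,\qquad\operatorname{Var}(\pi_n(\phi)\mid\mathcal F_n)\le\frac{C\mu_n^\beta(U')}{c_\delta L}.$$
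With (F2) this gives
$$\limsup_n\mathbb E|\pi_n(\phi)-\mu^\beta(\phi)|\le C(c_\delta L)^{-1/2}+o_{\delta\to0}(1). \tag{10}$$

We next bound the $\pi_n$-mass of the points that violate (9). On $\mathcal H_n(x)$, violating the first condition forces $\zeta_n>n^{-2}e^{8\rho}$. By Lemma 4 this has probability at most $Cn^{3/2}e^{-4\rho}$. Since $\Psi\le e^{2\rho}/(c_\delta L)$, the expected contribution tends to zero.

By (I), the second condition is independent of $\Psi(x)$ under $\mathbb Q_x$, given $\mathcal F_n$. Also $\mathbb Q_x[\Psi\mid\mathcal F_n]\le1$. Hence
$$\limsup_n\mathbb E\,\pi_n(U'\setminus Z_{n,L})\le p(r). \tag{11}$$

Choose $\phi_1,\phi_2,\dots$ as above so that the indicator of every open subset of $U'$ is an increasing limit of functions $\phi_j$ supported in that subset. If $\operatorname{supp}\phi_j$ misses $Z$, then it misses $Z_{n,L}$ for all large $n$. Thus, for each $K$,
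$$\max_{j\le K}\mu^\beta(\phi_j)1_{\{\operatorname{supp}\phi_j\cap Z=\emptyset\}}\le\liminf_n\Big(\pi_n(U'\setminus Z_{n,L})+\sum_{j\le K}|\pi_n(\phi_j)-\mu^\beta(\phi_j)|\Big).$$
Take expectations and use Fatou's lemma, (10) and (11). Then let $L\to\infty$, $\delta\to0$ and $K\to\infty$, in this order. ∎

### 3.4 Conclusion

Let $u$ be a solution in a neighbourhood of $\overline U$, and write $\|u\|$ for its $L^2(U,\mu)$ norm. By Weyl's lemma,
$$\lambda u=Gu+g\quad\text{with }g\text{ harmonic in }U.$$
This holds Lebesgue-a.e., then quasi-everywhere by taking limits of ball averages, and therefore $\mu$-a.e.

Let $\tau:[0,\infty)\to[0,1]$ be continuous, equal to 0 on $[0,1/2]$ and to 1 on $[1,\infty)$. The function
$$u_r(x)=g(x)+\int_UG(x,y)\,\tau(|x-y|/r)\,u(y)\,\mu(dy)$$
is continuous in $U$. By (3), $u_r\to\lambda u$ $\mu$-a.e. as $r\to0$. We claim that
$$|u_r|\le C\varepsilon\|u\|\quad\text{on }Z(\varepsilon,r), \tag{12}$$
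where $C$ depends only on $U$.

By continuity it suffices to consider $x=\lim x_n$, with $x_n\in Z_{n,L}$ along a subsequence. Let $\psi_n$ be as in (4). Since $G|\psi_n|\in L^2(U,\mu)$, Fubini's theorem gives
$$\int g\psi_n\,d\mu+\int_Uu\,(G\psi_n-\lambda\psi_n)\,d\mu=0 .$$
The first integral is $g(x_n)+O(e^{-2n})$.

In the second integral, the ball $B(x_n,e^{-n})$ contributes at most $L\|u1_{B(x_n,e^{-n})}\|$. This tends to zero because $\mu$ is atomless. Outside this ball, (4) and the bound $|\nabla_xG(x,y)|\le C/|x-y|$ give
$$G\psi_n(y)=G(x_n,y)+O(e^{-n}).$$
By (9), the annulus $\mathbb A_n(x_n)$ contributes $O(\|u1_{\mathbb A_n(x_n)}\|)=o(1)$. By (9) and Cauchy–Schwarz, the remaining region contributes $u_r(x_n)-g(x_n)$, up to an error of at most $C\varepsilon\|u\|+o(1)$. This proves (12).

Choose $r_i\to0$ with $\sum p(r_i)<\infty$. By Lemma 8, almost surely $\mu^\beta$-a.e. point of $U'$ lies in $Z(\varepsilon,r_i)$ for all large $i$. This event does not depend on $u$. On it, $|\lambda u|\le C\varepsilon\|u\|$ holds $\mu^\beta$-a.e. in $U'$.

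Now take $\varepsilon\to0$ and $\beta\to\infty$ along sequences, and let $U,U'$ range over rational discs. Almost surely every solution in an open set $O$ vanishes $\mu$-a.e. It is then harmonic, and it is zero because $\mu$ has full support. ∎

## 4. Proof of Theorem 2, parts 1 and 2

**Part 1.** Work on the event that Theorem 3 holds for all rational $E>0$. Suppose that such an $E$ lies outside $\sigma(H_D)$. Let $O$ be an open disc with $\overline O\subset D$.

If $f$ vanishes on $O$, then $(H_D-E)^{-1}f$ is a solution in $O$, so it also vanishes there. Thus $L^2(D\setminus O,\mu)$ is invariant under the self-adjoint operator $(H_D-E)^{-1}$, and hence under $e^{-tH_D}$. This says that LBM started from $\mu$-a.e. point of $D\setminus O$ never enters $O$ before leaving $D$. That is false, since LBM traces Brownian paths and $\mu$ has full support. The spectrum is closed, so it equals $[0,\infty)$.

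**Part 2.** An eigenfunction with eigenvalue 0 is constant on $\mathbb R^2$. It is zero because $\mu(\mathbb R^2)=\infty$ by stationarity.

Since $\mu$ is atomless, any other eigenfunction is nonzero in $L^2(\mu)$ on two rational discs $U_1,U_2\subset D$ with disjoint closures. Fix such discs. Choose $0\le\varphi\in C_c^\infty$, positive on $U_2$ and zero on $U_1$, and put $\mu_t=e^{t\varphi}\mu$. These measures agree on $U_1$ and give the same form domain.

Let $\mathcal N$ be the set of $E>0$ for which a nonzero solution exists in $U_1$. By Theorem 3 and Fubini's theorem, $\mathcal N$ is almost surely Lebesgue-null. Fix such a realisation.

Let $\mathcal S\subset\mathbb R^2\times L^2(\mu)$ be the set of triples $(t,E,u)$ where $u$ is a real eigenfunction for $\mu_t$, has eigenvalue $E>0$, and is nonzero on both discs. Every such $E$ lies in $\mathcal N$. For two triples, computing $\mathcal E(u,u')$ in two ways gives
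$$(E-E')\int uu'e^{t\varphi}d\mu=E'\int uu'\,(e^{t'\varphi}-e^{t\varphi})\,d\mu .$$
Let both triples approach $(t_0,E_0,u_0)\in\mathcal S$ with $t\ne t'$. The right side divided by $t'-t$ tends to $E_0\int u_0^2\varphi e^{t_0\varphi}d\mu>0$. So each point of $\mathcal S$ has a neighbourhood in $\mathcal S$ on which $|t-t'|\le C|E-E'|$.

By separability, countably many of these neighbourhoods cover $\mathcal S$. The values of $t$ that occur in $\mathcal S$ therefore form a countable union of Lipschitz images of subsets of $\mathcal N$. This is a null set.

By Fubini's theorem there is a deterministic $t$ for which $\mu_t$ almost surely has no such eigenfunction. But $\mu_t$ is the measure of $h+t\varphi/2$, whose law is equivalent to that of $h$ by the Cameron–Martin theorem. So the same holds for $\mu$. ∎

## 5. Proof of Theorem 2, part 3

Let $\mathcal D_k$ be the family of half-open dyadic squares of side $2^{-k}$, and let $Q_k(x)\in\mathcal D_k$ be the square containing $x$. Put
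$$N_k=\{x:\operatorname{dist}(x,\partial Q_k(x))\le4^{-k}\},\qquad\operatorname{Per}_\nu(A)=\sum_{k\ge0}\sum_{Q\in\mathcal D_k}\sqrt{\nu(Q\cap A)\,\nu(Q\setminus A)} .$$
The quantity $\operatorname{Per}_\nu$ is increasing in $\nu$, invariant under complements, and countably subadditive under unions.

### 5.1 A deterministic criterion

**Proposition 9.** Let $\nu$ be admissible on a bounded open set $D$. Suppose that:

* (a) $\nu(N_k)\le C2^{-k/2}$ for all $k$;
* (b) there are Borel sets $A_p$ such that $\nu(A_p^c)+\operatorname{Per}_\nu(A_p)\to0$ and, for each $p$, $\ \sup_{x\in A_p}\sup_kk^4\nu(Q_k(x))<\infty$.

Then $R$ has no absolutely continuous spectrum.

*Proof.* Write $A=A_p$.

**Compactness.** We have $G(x,y)^2\le C+C\sum_kk\,1_{\{|x-y|\le4^{-k}\}}$. If $|x-y|\le4^{-k}$, then $y\in Q_k(x)$ or $x\in N_k$. So (a) and (b) give $\int_A\int G^2d\nu\,d\nu<\infty$. Hence $1_AR=(1_AG)(1-R)$ is compact.

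**The commutator.** Let $p_t^D$ be the killed heat kernel. Put $I_0=[1/64,\infty)$, and $I_k=[64^{-k-1},64^{-k})$ for $k\ge1$. Let $\Theta_k:L^2(I_k\times D,dt\,dz)\to L^2(\nu)$ have kernel $p^D_{t/2}(x,z)$. As kernels, $G=\sum_k\Theta_k\Theta_k^*$. Since $\int_{I_k}p^D_t(x,x)dt\le C$ uniformly,
$$\|1_Y\Theta_k\|_{HS}^2\le C\nu(Y)\quad\text{for every Borel set }Y. \tag{13}$$

Let $\Theta_k'$ have the same kernel restricted to $z\in Q_k(x)$. It also satisfies (13). For $k\ge1$, the Gaussian bound on $p^D$ gives
$$\|\Theta_k-\Theta_k'\|_{HS}^2\le C\nu(N_k)+Ce^{-4^k}\le C2^{-k/2}.$$
In trace norm, therefore, $\|\Theta_k\Theta_k^*-\Theta_k'\Theta_k'^*\|_1\le C2^{-k/4}$. The kernel of $\Theta_k'\Theta_k'^*$ vanishes unless $x$ and $y$ lie in the same square of $\mathcal D_k$. So (13) gives
$$\|1_A\Theta_k'\Theta_k'^*1_{A^c}\|_1\le C\sum_{Q\in\mathcal D_k}\sqrt{\nu(Q\cap A)\nu(Q\setminus A)} .$$
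Use these bounds for $k\ge k_0$, and use (13) directly for $k<k_0$. The operator $K$ with kernel $1_A(x)G(x,y)1_{A^c}(y)$ then satisfies
$$\|K\|_1\le C\big(k_0\sqrt{\nu(A^c)}+\operatorname{Per}_\nu(A)+2^{-k_0/4}\big)$$
for every $k_0\ge1$. Thus $\|K\|_1\to0$ as $p\to\infty$.

Both $1_A$ and $R$ preserve $\mathcal C$. By Lemma 5,
$$[1_A,R]=(1-R)(K-K^*)(1-R)$$
on $\mathcal C$, and hence everywhere. So $\|[1_A,R]\|_1\to0$.

**Conclusion.** Suppose that $R$ has absolutely continuous spectrum. Choose $f\ne0$ whose spectral measure is supported away from 0 and has a density bounded by some $M$. Put $f_t=e^{-itR}f$. Then $f=Rf'$ with $f'$ in the absolutely continuous subspace. Compactness of $1_AR$ and the Riemann–Lebesgue lemma give $\|1_Af_t\|\to0$.

By Plancherel's theorem, $\int|\langle g,f_t\rangle|^2dt\le2\pi M\|g\|^2$ for every $g$. Expanding the commutator in its singular vectors, we get
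$$\|1_Af\|^2\le\int_0^\infty|\langle f_t,[1_A,R]f_t\rangle|\,dt\le2\pi M\,\|[1_A,R]\|_1 .$$
Letting $p\to\infty$ gives $f=0$, a contradiction. ∎

It remains to verify (a) and (b) for $\mu$ restricted to a large square $\mathcal K$ that is a union of unit squares. They then hold for $\mu|_D$ whenever $D\subset\mathcal K$. Condition (a) follows from $\mathbb E\mu^\beta(N_k\cap\mathcal K)\le C2^{-k}$, the Borel–Cantelli lemma and (F2). We turn to (b).

### 5.2 Scales that carry mass

For a large integer $n$, put
$$V(x)=\{k\ge0:\ \mu(Q_k(x)\setminus Q_{k+1}(x))\ge(n+k)^{-10}\}.$$
Set $Q_\infty(x)=\{x\}$, which has zero mass. For $k<l\le\infty$, summing over scales shows that
$$\mu(Q_k(x)\setminus Q_l(x))\ge n^{-8}\ \Longrightarrow\ V(x)\cap[k,l)\neq\emptyset. \tag{14}$$
Write $\lesssim$ for an inequality up to a constant times a fixed power of $\log n$.

**Lemma 10.** Let $r\le4$. Let $1\le s_1<\dots<s_r\le n$ be integers with $s_{l+1}\ge2s_l$, and put $s_{r+1}=\infty$. Then
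$$\mathbb E\,\mu^\beta\{x\in\mathcal K:V(x)\text{ meets each }[s_l,s_{l+1})\}\lesssim\prod_{l\le r}s_l^{-1/2}.$$

*Proof.* By (2) we may take $x$ uniform in $\mathcal K$ and the field with law $\mathbb Q_x$. By Lemma 4 and elementary bounds, outside an event of probability $Cn^{-9}$ we have, for all $k,j\ge0$,
$$\operatorname{dist}(x,\partial Q_{k+1}(x))>2^{-k}(n+k)^{-10},\qquad\zeta_j\le(n+j)^{30},\qquad\operatorname{osc}_{[j,j+1]}S\le\log(n+j).$$
The exceptional probability is smaller than the claimed bound.

When these conditions hold, $Q_k(x)\setminus Q_{k+1}(x)$ is covered by the annuli $\mathbb A_j$ with $|j-k\log2|\le C\log(n+k)$. If $k\in V(x)$, one of these $j$ has $S_j\le C\log(n+k)$. Consequently $S_{k\log2}\le C\log^2(n+k)$.

Now $S$ is the modulus of a three-dimensional Brownian motion. With $k_0=0$, the probability that the last inequality holds at given indices $1\le k_1<\dots<k_r$ is at most
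$$\prod_{l\le r}C\log^6(n+k_l)\,(k_l-k_{l-1})^{-3/2}.$$
The sum of the last factor over $k_r\ge s_r$ is $\lesssim(s_r-k_{r-1})^{-1/2}$. For the other sums, work backwards using
$$\sum_{s_l\le k'<s_{l+1}}(k'-k)^{-3/2}(s_{l+1}-k')^{-1/2}\le C(s_l-k)^{-1/2}s_{l+1}^{-1/2}\qquad(0\le k<s_l).$$
This inequality follows by splitting the sum at $k'=\frac34s_{l+1}$. ∎

### 5.3 Cutting out the heavy squares

We enlarge the union of the heavy squares of level $n$ by removing a heavy square at an earlier level whenever it is well isolated.

Let $M$ be a large power of two, and set
$$n_0=0,\qquad(n_1,n_2,n_3,n_4,n_5)=(M^{10},M^{21},M^{43},M^{67},M^{73}),\qquad n=n_5.$$
Call a dyadic square in $\mathcal K$ *heavy* if its mass is at least $n^{-4}$. Define
$$\Gamma^l=\{x:Q_{n_{l+1}}(x)\text{ is heavy},\ \ \mu(Q_{n_l}(x)\setminus Q_{n_{l+1}}(x))<n^{-8}\}\qquad(l=1,2,3),$$
$$\Gamma^4=\{x:Q_{n_5}(x)\text{ is heavy}\},\qquad\Gamma=\Gamma_M=\Gamma^1\cup\dots\cup\Gamma^4 .$$
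Each $\Gamma^l$ is a union of heavy squares of level $n_{l+1}$.

**Lemma 11.** $\mathbb E\big[\mu(\Gamma)+\operatorname{Per}_{\mu|_{\mathcal K}}(\Gamma);\ \mu=\mu^\beta\text{ on }\mathcal K\big]\lesssim M^{-1/4}$.

*Proof.* By (14), $V(x)$ meets $[n_2,\infty)$ for every $x\in\Gamma$. So $\mathbb E\mu^\beta(\Gamma)\lesssim n_2^{-1/2}$. By Cauchy–Schwarz, level $k=0$ contributes $\lesssim n_2^{-1/4}$ to the expected value of Per. Levels $k\ge n$ contribute nothing.

Let $k\ge1$ lie in $[n_i,n_{i+1})$, with $0\le i\le4$. Let $Q\in\mathcal D_k$ meet both $\Gamma$ and its complement. Then $Q$ misses $\Gamma^l$ for $l<i$, since otherwise it would be contained in $\Gamma^l$. So it meets some $\Gamma^l$ with $l\ge i$. It then contains a heavy square, so it is heavy.

If $\mu(Q\setminus\Gamma)<n^{-8}$, then $Q$ contributes at most $n^{-2}\mu(Q)$. All such squares, over all levels, contribute at most $\mu(\mathcal K)/n$. Let $Y_k$ be the union of the other squares $Q\in\mathcal D_k$ that meet both $\Gamma$ and its complement. They contribute at most $\sqrt{\mu(Y_k)\mu(Y_k\cap\Gamma)}$.

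Let $x\in Y_k$. For $1\le l<i$, the square $Q_{n_{l+1}}(x)$ is heavy and $x\notin\Gamma^l$. By (14), $V(x)$ meets $[n_l,n_{l+1})$. It also meets $[k,\infty)$, because $Q_k(x)$ is heavy. Lemma 10 gives
$$\mathbb E\mu^\beta(Y_k)\lesssim\Pi_ik^{-1/2},\qquad\text{where }\Pi_i=\prod_{1\le l<i}n_l^{-1/2}. \tag{15}$$

Now let $i\le3$ and $x\in Y_k\cap\Gamma^l$, so that $l\ge i$. Since $Q_{n_{l+1}}(x)\subset\Gamma$,
$$\mu(Q_k(x)\setminus Q_{n_{l+1}}(x))\ge\mu(Q_k(x)\setminus\Gamma)\ge n^{-8}.$$
This rules out $l=i$, because $Q_k(x)\subset Q_{n_i}(x)$. Thus $V(x)$ meets both $[k,n_{l+1})$ and $[n_{l+1},\infty)$, for some $n_{l+1}\ge n_{i+2}$. Lemma 10 gives
$$\mathbb E\mu^\beta(Y_k\cap\Gamma)\lesssim\Pi_ik^{-1/2}n_{i+2}^{-1/2}. \tag{16}$$

Apply Cauchy–Schwarz and sum over $k\in[n_i,n_{i+1})$. For $i\le3$, (15) and (16) bound the expected contribution by $\Pi_in_{i+1}^{1/2}n_{i+2}^{-1/4}$, up to logarithms. For $i=4$, (15) alone bounds it by $\Pi_4n_5^{1/2}$. The exponents of $M$ are as follows.

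| $i$ | exponent of $M$ |
|---|---|
| 0 | $10/2-21/4=-1/4$ |
| 1 | $21/2-43/4=-1/4$ |
| 2 | $-10/2+43/2-67/4=-1/4$ |
| 3 | $-31/2+67/2-73/4=-1/4$ |
| 4 | $-74/2+73/2=-1/2$ |

This proves the lemma. ∎

By Lemma 11 and (F2), $\sum_q\big(\mu(\Gamma_{2^q})+\operatorname{Per}(\Gamma_{2^q})\big)<\infty$ almost surely. Put
$$A_p=\mathcal K\setminus\bigcup_{q\ge p}\Gamma_{2^q}.$$
By subadditivity, $\mu(\mathcal K\setminus A_p)+\operatorname{Per}(A_p)\to0$. For $x\in A_p$ we have $\mu(Q_n(x))<n^{-4}$ for all $n=2^{73q}$ with $q\ge p$. Monotonicity in the level then gives $\mu(Q_k(x))\le C_pk^{-4}$ for all $k\ge1$. This is condition (b), and Proposition 9 proves Theorem 2(3). ∎

## 6. Proof of Theorem 1

**Construction.** Under every $\mathbf P_x$, the position $W_\varepsilon$ has a density. By [RV] and the Markov property, $F^0\circ\vartheta_\varepsilon$ is a.s. a homeomorphism for every $\varepsilon>0$. The limit in (1) is increasing and defines an additive functional. Either $F$ is a homeomorphism of $[0,\infty)$, or $F_t=\infty$ for all $t>0$. By Blumenthal's zero-one law, one of these alternatives has $\mathbf P_x$-probability one. The second means that $x$ is a trap.

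For $s>0$ put $\phi_s(x)=\mathbf E_xe^{-F_s}$. This is the decreasing limit of the functions $\mathbf E_x\exp(-F^0_{s-\varepsilon}\circ\vartheta_\varepsilon)$, which are continuous because they are heat convolutions of bounded functions. So $\phi_s$ is upper semicontinuous, and the trap set $\mathcal T=\{\phi_s=0\}$ is a $G_\delta$ set.

The increments of $F$ after any positive time are finite. By the strong Markov property, $W$ cannot hit $\mathcal T$ at a positive time, so $\mathcal T$ is polar. On the invariant set $\mathbb R^2\setminus\mathcal T$, the process $\mathcal B$ is a time change by a continuous, strictly increasing, unbounded additive functional. On $\mathcal T$ it is constant. It is therefore a conservative strong Markov process with continuous paths. It agrees with the process of [RV] for quasi-every starting point, so it is $\mu$-symmetric. This proves part 1.

**Traps are dense.** Suppose that $\phi_1\ge c>0$ on some disc. Then there is $t_0$ such that $\mathbf P_x(F_1\le t_0)\ge c/2$ on that disc. Choose a subdisc $O$ so small that $W$ stays in $O$ until time 1 with probability at most $c/4$.

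From every point of $O$, LBM then exits $O$ by time $t_0$ with probability at least $c/4$. So $e^{-t_0H_O}$ has norm at most $1-c/4$ on $L^\infty$. By symmetry and interpolation the same holds on $L^2$. This contradicts $0\in\sigma(H_O)$, the only part of Theorem 2 needed here. (That fact could also be obtained by the method of [W].)

The open sets $\{\phi_1<c\}$ are therefore dense. By Baire's theorem, $\mathcal T$ is dense.

**Continuity.** If $y\to x\in\mathcal T$, then $\phi_s(y)\to0$ for every $s>0$. So $F_s\to\infty$ in $\mathbf P_y$-probability, and the law of $\mathcal B$ converges to that of the constant path at $x$. If $x\notin\mathcal T$, then $\mathcal B$ is nonconstant under $\mathbf P_x$, while $x$ is a limit of traps. So the law is discontinuous at $x$. This proves part 2.

Finally, suppose that $f\in C_c$ and $P_tf=g$ $\mu$-a.e., with $g$ continuous. At each trap, $P_tf$ is continuous and equals $f$. Since $\mu$ has full support, $g=f$ on $\mathcal T$, and hence everywhere. Thus $e^{-tH_{\mathbb R^2}}f=f$. As 0 is not an eigenvalue, $f=0$. This proves part 3. ∎

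## 7. The zero-boundary field

**Theorem 12.** Let $\mu^O$ be the critical measure, defined as in Section 1, of the zero-boundary free field $h^O$ in a bounded domain $O$. Almost surely the corresponding operator $H_O$ has spectrum $[0,\infty)$ and no eigenvalues. If
$$\int_O|\log\operatorname{dist}(x,\partial O)|\,dx<\infty,$$
for example if $O$ is Lipschitz, then the spectrum is almost surely purely singular continuous.

*Proof.* On relatively compact subsets of $O$, the covariance form of $h^O$ is comparable to the squared $H^{-1}$ norm, and its kernel differs from that of $X_\infty$ by a smooth function. By Feldman–Hájek the laws are locally equivalent, so Theorem 3 and (3) hold for $\mu^O$. Section 4 applies with discs compactly contained in $O$ and $\varphi\in C_c^\infty(O)$. The eigenvalue 0 is excluded because $H_0^1(O)$ contains no nonzero constant. This proves the first assertion.

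For the second, apply the Markov property to the zero-boundary field in a disc containing $\overline O$. It gives an independent symmetric random harmonic function $\mathfrak h$ such that both $h^O\pm\mathfrak h$ have the law of the larger field on $O$. The measures $\mu^\pm=e^{\pm2\mathfrak h}\mu^O$ therefore satisfy (a) and (b) of Proposition 9. Since $\mu^O\le\mu^++\mu^-$, the measure $\mu^O$ is finite and satisfies (a).

Let $O_k$ be the union of the squares in $\mathcal D_k$ whose closures lie in $O$, and put $a_k=\mu^O(O\setminus O_k)$. The boundary hypothesis gives $\sum_k|O\setminus O_k|<\infty$. By (F2) and local equivalence, $\sum_k\mu^\pm(O\setminus O_k)<\infty$ almost surely. Hence $\sum a_k<\infty$.

A square of level $k$ contributes to $\operatorname{Per}_{\mu^O}(O_j)$ only if $k<j$ and its closure is not contained in $O$. So, by Cauchy–Schwarz and dominated convergence,
$$\operatorname{Per}_{\mu^O}(O_j)\le\sum_{k<j}\sqrt{a_ka_j}\longrightarrow0 .$$
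On $O_j$ we have $\mu^O\le C_j\mu^+$. If $A_p$ are the sets in (b) for $\mu^+$, then
$$\operatorname{Per}_{\mu^O}(O_j\cap A_p)\le\operatorname{Per}_{\mu^O}(O_j)+C_j\operatorname{Per}_{\mu^+}(A_p).$$
For $p=p(j)$ large enough, the sets $O_j\cap A_{p(j)}$ satisfy (b) for $\mu^O$. Proposition 9 completes the proof. ∎
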